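\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\vt}{\vartheta}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The spectral edge conjecture on periodic graphs]{The spectral edge conjecture\\ on periodic discrete graphs}
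\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on connected $\Z^d$-periodic graphs and the conjecture that their spectral edges are generically nondegenerate. Our results are as follows.
1) On every graph with $d\ge2$ and for any fixed edge weights, the conjecture holds for generic potentials as soon as the shortest period exceeds a constant depending only on the graph. Moreover, each edge of the spectrum is attained at a single pair of opposite quasimomenta, all critical points of simple bands are nondegenerate, and all band crossings are transversal.
2) When the weights are generic too, we decide the conjecture for every graph and every period lattice. It holds if and only if the fundamental graph has no vertex set of an explicit combinatorial type. In particular, it is true for all graphs if $d\le2$, and false for some graphs in each dimension $d\ge3$.
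\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction.}
This paper is about the shape of band functions at the ends of spectral gaps, for operators on periodic discrete graphs. Such operators are the tight binding models of crystals. The effective mass of an electron is the inverse Hessian of a band function at the end of a gap. Invertibility of this Hessian is also the standing hypothesis in theorems on Green functions, Liouville properties, homogenization and impurity states, see \cite{Ku16}.

Badanin, Korotyaev and Saburova \cite{BKS13} describe the Floquet matrices of graph Laplacians by means of edge indices. They locate the ends of the bands for special classes of graphs and show how a gap opens when the hexagonal lattice is perturbed. Effective masses on graphs are estimated in \cite{KS16}. What happens at a general gap is the subject of the \emph{spectral edge conjecture}, see \cite[Conjecture 5.25]{Ku16} and \cite{Ku23}. It asserts that, for generic parameters, each edge of the spectrum is attained by one band function, at finitely many points, with a nondegenerate Hessian.

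For $-\Delta+V$ in $\R^d$, Klopp and Ralston \cite{KR00} prove generic simplicity of the edges. In dimension two, Colin de Verdi\`ere \cite{CV91} treats small potentials, and Filonov and Kachkovskiy \cite{FK18} show that the global extrema are isolated. Also for $d=2$, Parnovski and Shterenberg \cite{PS17} remove degeneracies by perturbations with a larger period, and they discuss the discrete case as well. Tao and Yang \cite{TY26} have recently proved the conjecture for $-\Delta+V$ in all dimensions. Their proof uses unique continuation and an infinite-dimensional supply of potentials.

Neither tool exists on a graph, and the conjecture can fail there. For chessboard potentials on $\Z^2$ the gap edges are attained on lines \cite{FK18}; see \cite{PS17}, \cite{FK24} for related examples. Berkolaiko and Kha \cite{BK20} construct $\Z^3$-periodic quantum graphs with an edge attained on a curve, stably under perturbations.

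The positive results concern particular graphs. Gieseker, Kn\"orrer and Trubowitz \cite{GKT93} analyse generic potentials on $\Z^2$ under arithmetic restrictions on the periods. The size of the extremal level sets on $\Z^d$ is bounded in \cite{L22}, \cite{FK24}, \cite{FLL25}. Do, Kuchment and Sottile \cite{DKS20} propose to vary the edge weights, prove an algebraic dichotomy, and verify the conjecture for one diatomic graph. Faust and Sottile \cite{FS25} verify it for two infinite families. The conjecture for general graphs, with generic weights and potentials, is stated as open in \cite{FS25} and \cite{RST26}.

We have two aims:

1) to prove the conjecture on every periodic graph with $d\ge 2$ by varying the potential alone, provided that the potential has no short periods;

2) to decide it for every graph and every period lattice when the weights vary as well.

\subsection{Periodic graphs and fundamental graphs.}
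Let $\Gamma$ be a connected graph of bounded degree with vertex set $V$. Suppose that $\Z^d$ acts on $\Gamma$ freely by automorphisms $x\mapsto x+m$, with finitely many orbits. We assume that $\Gamma$ has no loops or multiple edges, since loops can be moved into the potential and parallel edges can be merged. We write $x\sim y$ for adjacent vertices. A vertex set is called connected if it induces a connected subgraph.

A \emph{period lattice} is a subgroup $\Lambda\subset\Z^d$ of finite index. Its shortest period is
$$
\ell(\Lambda)=\min\{|m|:\ m\in\Lambda,\ m\ne0\}.
$$
The \emph{fundamental graph} $\Gamma_\Lambda=\Gamma/\Lambda$ is finite and may have loops and multiple edges. We denote its vertex set by $V_\Lambda$ and put $\nu=|V_\Lambda|$. A closed path in $\Gamma_\Lambda$ lifts to a path in $\Gamma$ from some $x$ to $x+m$. The vector $m\in\Lambda$ is the \emph{index} of the closed path.

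\subsection{Schr\"odinger operators on graphs.}
We consider the operator on $\ell^2(V)$ given by
\begin{equation}
H=A+Q,\qquad (Af)(x)=\sum_{y\sim x}a_{xy}f(y).
\end{equation}
The weights $a_{xy}=a_{yx}\ne0$ and the potential $Q$ are real and $\Lambda$-periodic. The Laplacian of \cite{BKS13} corresponds to $a_{xy}=(\deg x\,\deg y)^{-1/2}$. The usual discrete Schr\"odinger operator corresponds to $a_{xy}=1$.

The quasimomentum $\vt$ runs over the torus $\T_\Lambda=\R^d/\Lambda^*$, where $\Lambda^*$ consists of all $\vt$ with $\lan m,\vt\ran\in2\pi\Z$ for every $m\in\Lambda$. The Floquet operator $H(\vt)$ is the action of $H$ on the functions satisfying
\begin{equation}\label{floq}
f(x+m)=e^{i\lan m,\vt\ran}f(x),\qquad x\in V,\quad m\in\Lambda,
\end{equation}
with the norm $\|f\|^2=\sum_{x\in V_\Lambda}|f(x)|^2$. Once representatives of $V_\Lambda$ are fixed, $H(\vt)$ is a Hermitian $\nu\times\nu$ matrix of trigonometric polynomials. Its eigenvalues $\lambda_1(\vt)\le\dots\le\lambda_\nu(\vt)$ are even functions of $\vt$, and
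$$
\sigma(H)=\bigcup_{n=1}^\nu\sigma_n,\qquad \sigma_n=\lambda_n(\T_\Lambda).
$$
The function $\lambda_n$ is analytic wherever it is a simple eigenvalue. We call $(\vt,E)$ a \emph{critical pair} if $E=\lambda_n(\vt)$ is a simple eigenvalue of $H(\vt)$ and $\nabla\lambda_n(\vt)=0$. The pair is \emph{nondegenerate} if the Hessian of $\lambda_n$ at $\vt$ is invertible.

A \emph{spectral edge} is a boundary point $E$ of $\sigma(H)$. It is \emph{regular} if it belongs to exactly one band $\sigma_n$ and all pairs $(\vt,E)$ with $\lambda_n(\vt)=E$ are nondegenerate. There are then only finitely many such $\vt$.

A property is \emph{generic} if it holds outside the zero set of a nonzero polynomial in the parameters. In particular, it holds on an open dense set of full measure. The spectral edge conjecture says that generically all spectral edges are regular.

\subsection{Perturbations of the potential.}

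\begin{theorem}\label{T1}
Let $d\ge2$. There is a number $L=L(\Gamma)$ such that, for every period lattice with $\ell(\Lambda)\ge L$, all nonzero $\Lambda$-periodic weights, and a generic $\Lambda$-periodic potential $Q$, the following statements hold.

i) Every spectral edge is regular, and it is attained only at the points $\pm\vt_0$ for one $\vt_0\in\T_\Lambda$.

ii) Every critical pair is nondegenerate. If $(\vt,E)$ and $(\tilde\vt,E)$ are critical pairs, then $\tilde\vt=\pm\vt$.

iii) Let $P$ be the orthogonal projection onto an eigenspace of $H(\vt)$, of dimension $\mu$. Then
\begin{equation}\label{span}
P,\quad P\,\partial_1H(\vt)P,\quad\dots,\quad P\,\partial_dH(\vt)P
\end{equation}
span the real space of Hermitian operators on this eigenspace. In particular, $\mu^2\le d+1$.
\end{theorem}

\noindent\textbf{Remark.}
1) For $d=2$ all eigenvalues are simple, so every band function is an analytic Morse function on the whole torus. For $d=3$ there are finitely many crossings, and they are double and conical. Such crossings are stable. This is why simplicity is required at the spectral edges only.

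2) By i), the effective masses at every spectral edge $E$ are finite, and the increment of the integrated density of states on the spectral side of $E$ is asymptotic to $C|\lambda-E|^{d/2}$ with $C>0$.

3) Every $\Z^d$-periodic operator acquires properties i)--iii) under an arbitrarily small periodic change of the potential. The period of this change depends neither on the operator nor on the size of the change.

4) A condition on $\Lambda$ is necessary, and it is not enough that $\nu$ be large, see Subsection \ref{ex}. We have not optimized $L$. We leave open which short period lattices are exceptional for given fixed weights.

\subsection{Perturbations of the weights and the potential.}
Now let $d\ge1$ and let $\Lambda$ be arbitrary. For $S\subset V_\Lambda$ let $\partial S$ be the set of vertices of $V_\Lambda\sm S$ adjacent to $S$. Let $S$ be nonempty and connected, and let $B\subset\partial S$. Consider the subgraph of $\Gamma_\Lambda$ formed by all edges inside $S$ and all edges from $S$ to $B$. We denote by $r(S,B)$ the dimension of the span of the indices of its closed paths, and we put $r(S)=r(S,\emptyset)$.

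\begin{definition}
A nonempty connected set $S\subset V_\Lambda$ is a \emph{trap} if
\begin{equation}\label{trap}
r(S,B)\ge r(S)+2|B|\qquad\text{for all } B\subset\partial S.
\end{equation}
Its \emph{defect} is $\delta(S)=d-r(S)-2|\partial S|\ge0$.
\end{definition}

The set $V_\Lambda$ is a trap of defect $0$. Any other trap has $\delta(S)\le d-2$.

\begin{theorem}\label{T2}
i) For generic $(a,Q)$ every spectral edge belongs to exactly one band. Moreover, suppose that a simple eigenvalue $\lambda_n$ has a local extremum at $\vt_0$, and let $S\subset V_\Lambda$ be the support of its eigenfunction. Then $S$ is a trap, the Hessian of $\lambda_n$ at $\vt_0$ has rank $d-\delta(S)$, and near $\vt_0$ the set $\{\lambda_n=\lambda_n(\vt_0)\}$ is an analytic manifold of dimension $\delta(S)$.

ii) Let $S$ be a trap with $\delta(S)>0$. Then, for a nonempty open set of positive weights and potentials, the edge of some gap is attained at all points of a manifold of dimension $\delta(S)$.

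iii) All spectral edges are regular for generic $(a,Q)$ if and only if $\Gamma_\Lambda$ has no trap of positive defect. In particular, the spectral edge conjecture holds for all graphs with $d\le2$.
\end{theorem}

\noindent\textbf{Remark.}
1) For $d=3$ the conjecture fails exactly when there are a vertex $w\in V_\Lambda$ and a component $S$ of $V_\Lambda\sm\{w\}$ with $r(S)=0$ and $r(S,\{w\})\ge2$.

2) The $d$-dimensional diamond lattice has a trap of defect $d-2$, see Subsection \ref{ex}. The mechanism in this example is a flexible closed polygon in the complex plane, and it is due to Berkolaiko and Kha \cite{BK20}. Item ii) extends it to all traps. The main point is item i), which shows that there is no other obstruction.

\medskip

The paper is organized as follows. In Section 2 we derive identities which must hold if a degeneracy persists on an open set of parameters. They say that certain quadratic expressions in solutions vanish at every vertex. In Section 3 we show that this is impossible if the potential is generic outside a bounded number of vertices. This result takes the place of unique continuation. Theorem \ref{T1} is deduced in Section 4. Section 5 contains the proof of Theorem \ref{T2} and the examples, and does not depend on Sections 3 and 4. The Appendix collects the facts on matrices, lattices and graphs used in the proofs.

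\section{Critical points depending on parameters}

In this section the parameter $p$ is either $Q$, with the weights fixed, or the pair $(a,Q)$. We describe $\vt$ by the numbers $\cos\lan m,\vt\ran$ and $\sin\lan m,\vt\ran$, with $m$ in a basis of $\Lambda$. Then $H(\vt)$ is polynomial in all the variables. The derivatives of a simple eigenvalue are rational functions of these variables and of the eigenvalue. By the Tarski--Seidenberg theorem, the conditions on eigenvalues, eigenfunctions, extrema and Hessians used below define semialgebraic sets. We need the following standard facts, see \cite{BCR98}.

\begin{proposition}\label{sel}
i) A semialgebraic function on $\R^k$ is analytic near a generic point.

ii) Let $\mathcal Z\subset\R^k\times\R^l$ be semialgebraic. Then either a generic point of $\R^k$ lies outside the projection of $\mathcal Z$, or $\mathcal Z$ contains the graph of an analytic map from an open ball $O\subset\R^k$ to $\R^l$.
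\end{proposition}

We may split $\mathcal Z$ into finitely many semialgebraic parts before applying ii). Thus supports, ranks and multiplicities can be assumed constant on $O$.

Let $\lambda(\vt,p)$ be a simple eigenvalue and let $\psi$ be its normalized eigenfunction, viewed as a function on $V$. First order perturbation theory gives
\begin{equation}\label{HF}
\frac{\partial\lambda}{\partial Q(x)}=|\psi(x)|^2,\qquad
\frac{\partial\lambda}{\partial a_{xy}}=2\Re\big(\overline{\psi(x)}\,\psi(y)\big).
\end{equation}
In the next lemma a prime denotes the partial derivative in any one coordinate of $p$. The first and second order quantities in it also appear in \cite{TY26}.

\begin{lemma}\label{stat}
Let $(\vt(p),E(p))$, $p\in O$, be an analytic family of critical pairs. Let $\xi(p)$ be an analytic family of vectors in the kernel of the Hessian $\cH$ of $\lambda$. Then the following holds at $\vt=\vt(p)$.

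i) $E'=\lambda'$ and $\partial_\xi\lambda'=0$.

ii) If $\vt(p)$ is constant, then $\partial_\xi^2\lambda'=0$.

iii) If $\vt$ is a local extremum, then there is $\eta\in\R^d$, the same for all coordinates of $p$, such that
$$
\lambda'\big(\vt+t\xi+\tfrac12t^2\eta\big)=\lambda'(\vt)+O(t^3).
$$
\end{lemma}

\begin{proof}
The identity $E'=\lambda'$ follows from $\nabla\lambda=0$. Differentiate $\nabla\lambda=0$ and $\lan\cH\xi,\xi\ran=0$ along the family. Since $\cH\xi=0$, we get
\begin{equation}\label{diff}
\cH\vt'+\nabla\lambda'=0,\qquad \nabla^3\lambda(\xi,\xi,\vt')+\partial_\xi^2\lambda'=0 .
\end{equation}
The scalar product of the first identity with $\xi$ gives i). The second identity gives ii).

At a local extremum the cubic form $\nabla^3\lambda(\zeta,\zeta,\zeta)$ vanishes for $\zeta\in\ker\cH$. By polarization, the functional $\nabla^3\lambda(\xi,\xi,\cdot)$ vanishes on $\ker\cH$. Hence it equals $-\lan\cH\eta,\cdot\ran$ for some $\eta$. Now \eqref{diff} gives $\partial_\eta\lambda'+\partial_\xi^2\lambda'=0$, and iii) follows from Taylor's formula.
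\end{proof}

The next statement is the discrete counterpart of the theorem of Klopp and Ralston \cite{KR00}.

\begin{lemma}\label{simple}
For generic $p$, every spectral edge belongs to exactly one band.
\end{lemma}

\begin{proof}
The functions $\min_\vt\lambda_n$ and $\max_\vt\lambda_n$ of $p$ are semialgebraic, so we may assume that they are differentiable at $p$. Let $E$ be a spectral edge with no spectrum immediately below it; the other case is symmetric. Then $E=\min_\vt\lambda_n$ for an $n$ such that all lower bands lie strictly below $E$.

Let $\lambda_n(\vt)=E$, let $\psi$ be any unit vector in $\ker(H(\vt)-E)$, and let $q$ be a real $\Lambda$-periodic function. Perturbation theory for a possibly multiple eigenvalue gives, as $t\downarrow0$,
$$
E(Q+tq)\le\lambda_n(\vt,Q+tq)\le E+t\lan q\psi,\psi\ran+O(t^2).
$$
Applying this to $q$ and $-q$, we find $|\psi(x)|^2=\partial E/\partial Q(x)$ for all $x$ and all such $\psi$. If the eigenspace had dimension at least two, then for each $x$ some unit $\psi$ would vanish at $x$. Then every $\psi$ would vanish everywhere. Hence $E$ is a simple eigenvalue wherever it is attained, and $\lambda_{n+1}$ does not attain it.
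\end{proof}

\section{Products of solutions}

In Sections 3 and 4 we assume that $d\ge2$ and that the weights are fixed. We write $A[Z,Z']$ for the submatrix of $A$ with rows in $Z$ and columns in $Z'$, and $A_Z=A[Z,Z]$.

\subsection{Sources.}
We call a finite set $D\subset V$ \emph{isolated} if its $\Lambda$-translates are pairwise disjoint and are not joined by edges. For such a set put $U=V\sm(D+\Lambda)$, and let $U_\Lambda$ be the image of $U$ in $V_\Lambda$. Fix a factorization into real matrices
\begin{equation}\label{fact}
A[V\sm D,D]=J\Phi,\qquad \kappa=\rank A[V\sm D,D],
\end{equation}
where $\Phi$ has $\kappa$ rows. The $\kappa$ columns of $J$ are supported on the neighbours of $D$ outside $D$, which lie in $U$. The \emph{source} of a function $f$ on $V$ is
$$
s_f(m)=\Phi\, f(\cdot+m)|_D\in\C^\kappa,\qquad m\in\Lambda .
$$

Let $\cP$ be a finite-dimensional space of complex functions on $\Lambda$, invariant under translations and under $m\mapsto-m$. Let $\cF$ be the space of functions $f$ on $V$ such that $m\mapsto f(x+m)$ belongs to $\cP$ for every $x$. This space is finite-dimensional, and it is invariant under $A$ and under multiplication by $\Lambda$-periodic functions.

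For $W\in\C^{U_\Lambda}$, the equation $(A+W)f=0$ on $U$ reads
\begin{equation}\label{dir}
(A_U+W)f|_U=-\sum_{m\in\Lambda}\big(Js_f(m)\big)(\cdot-m).
\end{equation}
We call $W$ \emph{nonresonant} if $A_U+W$ is invertible on $\cF|_U$. This holds for large constant $W$, and hence for generic $W$. For nonresonant $W$, solving \eqref{dir} defines a linear map
$$
\cE_W:\cP^\kappa\to\cF|_U
$$
which is rational in $W$. Every $f\in\cF$ that solves the equation on $U$ satisfies $f|_U=\cE_Ws_f$.

We apply this in two variables. Let $X\in\cF\otimes\cF$ satisfy
\begin{equation}\label{ker}
X(x,y)=X(y,x)=X(x+m,y+m),\qquad m\in\Lambda.
\end{equation}
The \emph{source} of $X$ is the matrix function
$$
Y(m)=\Phi\,X[D,D+m]\,\Phi^T.
$$
Its entries belong to $\cP$, and $Y(-m)=Y(m)^T$. For any $Y$ with these two properties, the function $\widehat Y(m,m')=Y(m'-m)$ is a symmetric element of $\cP^\kappa\otimes\cP^\kappa$. If $X$ solves $(A+W)X=0$ on $U$ in each variable, then
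\begin{equation}\label{XY}
X|_{U\times U}=(\cE_W\otimes\cE_W)\widehat Y.
\end{equation}

Every lattice has a basis $\gamma_1,\dots,\gamma_d$ with
\begin{equation}\label{LLL}
|\gamma_1|\cdots|\gamma_d|\le h_d\det\Lambda,\qquad h_d=2^{d(d-1)/4},
\end{equation}
see \cite{LLL82}. We fix such a basis of $\Lambda$ and put
$$
\cG=\{\gamma_j:\ 1\le j\le d\}\cup\{\gamma_j+\gamma_k:\ 1\le j<k\le d\}.
$$

\begin{theorem}\label{key}
There is $L=L(\Gamma)$ with the following property. Let $\ell(\Lambda)\ge L$, let $\gamma\in\cG$, and let $T\subset V_\Lambda$ with $1\le|T|\le2d+1$. Then there is an isolated set $D$, whose image in $V_\Lambda$ contains $T$, for which the following holds.

Let $\cP$ be as above. Let $\cB$ be a cone defined by homogeneous polynomial equations in a finite-dimensional complex vector space. Let $B\mapsto Y_B$ be a linear map from this space to the $\kappa\times\kappa$ matrices with entries in $\cP$, such that $Y_B(-m)=Y_B(m)^T$ and
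\begin{equation}\label{det}
B\in\cB,\quad Y_B(0)=Y_B(\gamma)=0\quad\Longrightarrow\quad B=0 .
\end{equation}
Then a generic $W\in\R^{U_\Lambda}$ is nonresonant, and there is no $B\in\cB\sm\{0\}$ for which $(\cE_W\otimes\cE_W)\widehat Y_B$ vanishes on the diagonal of $U\times U$.
\end{theorem}

Note that $B$ is allowed to depend on $W$. To prove the theorem we send the potential to infinity outside a specially chosen subgraph. In the limit, each entry of $Y_B(0)$ and $Y_B(\gamma)$ can be recovered from the diagonal.

\subsection{Proof of Theorem \ref{key}.}
Let $\varkappa$ be the maximal degree of $\Gamma$, and let $\varepsilon=\varepsilon(\Gamma)$ be the constant of Proposition \ref{coarse}. Put
$$
c=2d+1,\qquad N=c\varkappa^2+1,\qquad L=100\,c\,(N+1)^2/\varepsilon .
$$
We draw $\Gamma$ in $\R^d$ as in Proposition \ref{coarse}. Thus
$$
\Lambda=q_1\Z\times\dots\times q_d\Z,\qquad \gamma=q_1e_1,\qquad q_j\ge100\,c\,(N+1)^2 .
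$$
That proposition assigns to each $Z\subset\R^d$ a vertex set $[Z]$, which is connected if $Z$ is. The sets $[Z]$ and $[Z']$ are disjoint and not joined by an edge if $\dist(Z,Z')\ge3$.

\medskip
\noindent\emph{Step 1. Boxes and shells.}
The $j$-th coordinates of the vertices lying over $T$ occupy at most $c$ points of the circle $\R/q_j\Z$. For each $j$ we move the origin to the middle of the longest free arc. Then $T$ has a set of representatives $T_0$ located in $\prod_j[\,q_j/(2c),\,q_j-q_j/(2c)\,]$. Define
$$
\Pi_l=\prod_{j=1}^d\big[10(l+1),\,q_j-10(l+1)\big],\quad 0\le l\le N,\qquad \Omega=[\Pi_0].
$$
The set $\Omega$ is isolated, and $T_0$ is located in the interior of $\Pi_N$. The $N$ \emph{shells} $[\partial\Pi_l]$, $1\le l\le N$, are disjoint subsets of $\Omega$. They are connected because $d\ge2$.

\medskip
\noindent\emph{Step 2. Hubs, paths and ports.}
The points
$$
z_k=\big(q_1,\ q_2/2+10k,\ q_3/2,\dots,\ q_d/2\big),\qquad 1\le k\le 2N(N+1),
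$$
lie midway between $\Pi_0$ and $\Pi_0+\gamma$. Divide them into $2N$ groups of $N+1$ consecutive points. If $Z_j$ is the segment spanned by the $j$-th group, we call $K_j=[Z_j]$ the $j$-th \emph{hub}. In each group we call the last index \emph{feeding} and the other $N$ indices \emph{testing}.

If $k$ is the feeding index of a group $j>N$, let $I_k$ be the segment from $z_k$ to $z_k+10e_1$, and put $\Omega_k=\Omega+\gamma$. For all other $k$, let $I_k$ be the segment from $z_k$ to $z_k-10e_1$, and put $\Omega_k=\Omega$.

For $k$ in the $j$-th group, the connected set $[I_k]$ meets both $\Omega_k$ and $K_j$. Take a shortest path from $\Omega_k$ to $K_j$ within $\Omega_k\cup[I_k]\cup K_j$. We call its sequence of interior vertices $u_1^k,u_2^k,\dots$ the $k$-th \emph{path}. It has at least three vertices, lies in $[I_k]$, and is an induced path. Only its first vertex is adjacent to $\Omega_k$, and only its last vertex is adjacent to $K_j$.

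The set $\Omega$, the hubs, the paths and all their $\Lambda$-translates are pairwise disjoint. The only edges between different sets in this list are those at the two ends of a path, just described, and their translates. Indeed, in all other cases the underlying subsets of $\R^d$ are at distance at least $10$.

The $k$-th \emph{port} is $x_k=u_1^k$ if $\Omega_k=\Omega$, and $x_k=u_1^k-\gamma$ otherwise. Let $\Omega'$ be the union of $\Omega$ and all ports. The port $x_k$ is adjacent to a vertex of $[z]$ for some $z\in\Pi_0$, and this $z$ is within distance $3$ of the line $z_k+\R e_1$. We call
$$
\{x_k\}\cup\big[\Pi_0\cap(z+\R e_1)\big]\subset\Omega'
$$
the \emph{chord} of $x_k$. It is connected and meets every shell. It lies within distance $4$ of the line $z_k+\R e_1$, so different chords are disjoint.

\medskip
\noindent\emph{Step 3. The set $D$.}
Consider all sets $D$ with $T_0\subset D\subset\Omega'$ which omit at least $N$ ports. Choose one for which $\kappa=\rank A[\Omega'\sm D,D]$ is minimal and, subject to this, $|D|$ is minimal. Since $T_0$ is one of these sets, $\kappa\le c$. Removing a connected component from $D$ does not increase the rank. Hence every component of $D$ meets $T_0$.

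By Proposition \ref{mat}.i, at most $c\varkappa^2<N$ edges join $D$ to $\Omega'\sm D$. So the chord of one of the omitted ports contains no such edge, and therefore this chord is disjoint from $D$. Also, some shell $[\partial\Pi_l]$ contains no such edge. This shell meets the chord, so it too is disjoint from $D$.

A path which starts in $T_0$ and leaves the interior of $\Pi_l$ has an edge meeting $\partial\Pi_l$, and the ends of that edge belong to the shell. Hence $D$ is located in the interior of $\Pi_l\subset\Pi_1$. It follows that $D$ and all its neighbours in $\Gamma$ belong to $\Omega$. Thus $D$ is isolated and contains no port, and $\kappa$ is the rank in \eqref{fact}. By minimality, for every set $F$ of $N$ ports,
\begin{equation}\label{cut}
\rank A[\Omega'\sm D',D']\ge\kappa\qquad\text{whenever}\quad D\subset D'\subset\Omega'\sm F .
\end{equation}

\medskip
\noindent\emph{Step 4. A subgraph and a potential on it.}
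Let $G_j$ consist of the hub $K_j$, the vertices $u_2^k,u_3^k,\dots$ of its feeding path, and the vertices $u_3^k,u_4^k,\dots$ of each of its testing paths. Put
$$
R_0=(\Omega'\sm D)\cup\bigcup_{j\le N}G_j\cup\bigcup_{j>N}(G_j-\gamma),\qquad R=R_0+\Lambda\subset U .
$$
Steps 2 and 3 give the following properties.

(a) The set $D\cup R_0$ is isolated and contains all neighbours of $D$.

(b) The set $G_j$ is connected. The only edge joining it to the rest of $(D\cup R_0)+\Lambda$ is the edge $u_1^ku_2^k$ of its feeding path.

(c) If $k$ is testing, then $u_2^k\in U\sm R$. All neighbours of $u_2^k$ lie in $U$, and its neighbours in $R$ are exactly $u_1^k$ and $u_3^k$.

\smallskip
Let $W^0$ be a generic real function on $R_0$. By (a) it extends periodically to $R$. We may assume that $A_{R_0}+W^0$ and all $A_{G_j}+W^0$ are invertible. For $x\in R_0$, let $\rho_x$ be the row of $-(A_{R_0}+W^0)^{-1}J$ with index $x$. We claim that we may also assume the following.

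(d) For every set $F$ of $N$ ports, the rows $\rho_x$, $x\in F$, span $\C^\kappa$.

(e) If $k$ is the feeding index of the $j$-th group, then the column of $(A_{G_j}+W^0)^{-1}$ with index $u_2^k$ has no zero entries.

\smallskip
For (d), apply Proposition \ref{mat}.ii to the sets $D$, $R_0$ and $F$. Each matrix $A[(D\cup R_0)\sm D',D']$ occurring there has the submatrix $A[\Omega'\sm D',D'\cap\Omega']$, whose rank is at least $\kappa$ by \eqref{cut}. For (e), apply the same proposition to the sets $\{u_1^k\}$, $G_j$ and $\{y\}$, for each $y\in G_j$. All the ranks are positive because $G_j\cup\{u_1^k\}$ is connected.

\medskip
\noindent\emph{Step 5. Passage to the limit.}
Call a nonresonant $W\in\C^{U_\Lambda}$ \emph{bad} if $(\cE_W\otimes\cE_W)\widehat Y_B$ has zero diagonal for some $B\in\cB\sm\{0\}$. These equations are linear in $B$, and their coefficients are regular functions of the nonresonant $W$. Projection along a projective variety is a closed map. So the bad $W$ form a Zariski closed subset of the set of nonresonant ones, and it is enough to find one nonresonant $W$ which is not bad.

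Let $W^t=W^0$ on $R$ and $W^t=t$ on $U\sm R$. By (a), the operator $A_R+W^0$ is a direct sum of copies of $A_{R_0}+W^0$, so it is invertible on $\cF|_R$. By the Schur complement formula, $W^t$ is nonresonant for large $t$, and
$$
(A_U+W^t)^{-1}\to(A_R+W^0)^{-1}\oplus0\quad\text{on }\ \cF|_U,\qquad t\to\infty .
$$
Hence $\cE_{W^t}\to\cE_\infty$, where $\cE_\infty s$ vanishes on $U\sm R$ and
$$
(\cE_\infty s)(x+m)=\rho_xs(m),\qquad x\in R_0,\quad m\in\Lambda.
$$

Suppose that $W^t$ is bad for all large $t$. Choose unit vectors $B_t\in\cB$ such that $X_t=(\cE_{W^t}\otimes\cE_{W^t})\widehat Y_{B_t}$ has zero diagonal. Along a sequence, $B_t$ tends to a unit vector $B\in\cB$, and $X_t$ tends to $X=(\cE_\infty\otimes\cE_\infty)\widehat Y_B$. The function $X$ is symmetric, has zero diagonal, and is supported in $R\times R$. Moreover,
\begin{equation}\label{rows}
X(x,y+m)=\rho_xY_B(m)\rho_y^T,\qquad x,y\in R_0,\quad m\in\Lambda .
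\end{equation}

Let $k$ be a testing index of the $j$-th group, and put $u=u_2^k$. Every $f$ in the range of $\cE_{W^t}$ satisfies $\sum_{y\sim u}a_{uy}f(y)=-tf(u)$. Therefore
$$
\sum_{y\sim u}\sum_{y'\sim u}a_{uy}a_{uy'}X_t(y,y')=t^2X_t(u,u)=0 .
$$
Pass to the limit on the left. By (c), only $y,y'\in\{u_1^k,u_3^k\}$ contribute. The diagonal terms vanish, so $X(x_k,u_3^k)=0$.

Let $k'$ be the feeding index of the same group. The function $X(x_k,\cdot)$ belongs to the range of $\cE_\infty$, so it solves $(A_R+W^0)f=0$ on $G_j$. By (b) and (e), its value at $u_3^k$ is a nonzero multiple of its value at $u_1^{k'}$. Thus $X(x_k,u_1^{k'})=0$. By \eqref{rows},
$$
\rho_{x_k}Y_B(0)\rho_{x_{k'}}^T=0\quad\text{if } j\le N,\qquad
\rho_{x_k}Y_B(\gamma)\rho_{x_{k'}}^T=0\quad\text{if } j>N .
$$
Apply (d) to the $N$ testing ports of each group. We get $Y_B(0)\rho_{x_{k'}}^T=0$ for the feeding ports of the first $N$ groups, and $Y_B(\gamma)\rho_{x_{k'}}^T=0$ for those of the last $N$ groups. Applying (d) to these two sets of ports gives $Y_B(0)=Y_B(\gamma)=0$. By \eqref{det} we have $B=0$, a contradiction. \qed

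\section{Proof of Theorem \ref{T1}}

We first exclude finitely supported eigenfunctions of a simple kind. Generic absence of all flat bands is proved by Faust and Kachkovskiy \cite{FaK25}. We need only the following elementary case.

\begin{lemma}\label{flat}
For generic $Q$, no eigenfunction of $H$ is supported in an isolated set.
\end{lemma}

\begin{proof}
If there is such an eigenfunction, choose a real one $f$ with minimal support $Z$. The set $Z$ maps injectively to $V_\Lambda$. It cannot be split into two parts at graph distance at least $3$, since each part would carry an eigenfunction. So there are finitely many possible $Z$ up to translation by $\Lambda$.

Fix $Z$ and a vertex outside $Z$ adjacent to it. The equation at this vertex confines $f$ to a hyperplane in $\R^Z$. The restriction $Q|_Z=E-(Af)/f$ depends only on $E$ and on the line through $f$. Hence it lies in a semialgebraic set of dimension at most $|Z|-1$.
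\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
We take $L$ from Theorem \ref{key}. Item i) follows from ii) and Lemma \ref{simple}. To prove ii) and iii), we must show that none of the following occurs for generic $Q$. Equalities of quasimomenta are understood in $\T_\Lambda$.

1) A critical pair $(\vt,E)$ with $2\vt\ne0$ has a vector $\xi\ne0$ in the kernel of its Hessian.

2) The same happens with $2\vt=0$.

3) There are critical pairs $(\vt,E)$ and $(\tilde\vt,E)$ with $\tilde\vt\ne\pm\vt$.

4) For an eigenvalue $E$ of $H(\vt)$ of multiplicity $\mu\ge2$, the operators \eqref{span} do not span.

\smallskip
Suppose that one of these cases is not excluded generically. By Proposition \ref{sel}, it occurs for all $Q$ in a ball $O$, with data $\omega(Q)$ analytic in $Q$. Here $\omega$ is $(E,\vt,\xi)$, $(E,\vt,\tilde\vt)$ or $(E,\vt)$, so it has at most $2d+1$ real components. We shrink $O$ so that Lemma \ref{flat} applies on $O$ and $\omega$ has constant rank.

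Fix a nonempty level set $M$ of $\omega$. It is a submanifold of $\R^{V_\Lambda}$ of codimension at most $2d+1$. Hence there is $T\subset V_\Lambda$, with $1\le|T|\le2d+1$, such that the projection of $M$ to $\R^{V_\Lambda\sm T}$ has nonempty interior.

Let $\cP$ be spanned by the products of polynomials in $m$ of degree at most two with $e^{\pm i\lan m,\vt\ran}$, and in case 3 also with $e^{\pm i\lan m,\tilde\vt\ran}$. In each case we shall choose $\gamma\in\cG$ depending only on $\omega$. Theorem \ref{key} then provides $D$. We shall also specify a cone $\cB$ and a map $B\mapsto Y_B$, depending only on $\omega$ and $\kappa$, which satisfy \eqref{det}.

All these objects, and $E$, are constant on $M$. Since $U_\Lambda\subset V_\Lambda\sm T$, we can fix $Q\in M$ such that the conclusion of Theorem \ref{key} holds for $W=(Q-E)|_U$. This $Q$ has two properties.

\smallskip
(I) \emph{Let $X\in\cF\otimes\cF$ satisfy \eqref{ker}, solve $(H-E)X=0$ in each variable, and vanish on the diagonal. If its source is $Y_B$ with $B\in\cB$, then $B=0$.} This follows from \eqref{XY}.

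(II) \emph{If $\psi\ne0$ lies in $\ker(H(\vt)-E)$, then $\Phi\psi|_D\ne0$.} Otherwise $s_\psi=0$ by \eqref{floq}, and $\psi|_U=0$ because $W$ is nonresonant. Then \eqref{fact} shows that the restriction of $\psi$ to $D$, extended by zero, is an eigenfunction of $H$. This contradicts Lemma \ref{flat}.

\smallskip
In cases 1 and 2, let $\psi_t$ be a normalized eigenfunction at $\vt+t\xi$, analytic in $t$. Its eigenvalue is $E+O(t^3)$. Put
$$
X_t(x,y)=2\Re\big(\overline{\psi_t(x)}\,\psi_t(y)\big),\qquad s_t=\Phi\psi_t|_D,\qquad B(t)=\bar s_ts_t^T .
$$
The first two derivatives of $X_t$ at $t=0$ belong to $\cF\otimes\cF$, satisfy \eqref{ker}, and solve $(H-E)X=0$ in each variable. Their sources are the corresponding derivatives of
\begin{equation}\label{Yt}
B(t)e^{i\lan m,\vt+t\xi\ran}+B(t)^Te^{-i\lan m,\vt+t\xi\ran}.
\end{equation}
Below we use the fact that an antisymmetric matrix of rank at most one is zero.

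\medskip
\noindent\emph{Case 1.} By Lemma \ref{gam}.i, choose $\gamma\in\cG$ with $\lan\gamma,\xi\ran\sin\lan\gamma,\vt\ran\ne0$. Let $\cB$ be the set of pairs $B=(B_0,B_1)$ of $\kappa\times\kappa$ matrices with $\rank B_0\le1$, and let
$$
Y_B(m)=\big(B_1+i\lan m,\xi\ran B_0\big)e^{i\lan m,\vt\ran}+\big(B_1^T-i\lan m,\xi\ran B_0^T\big)e^{-i\lan m,\vt\ran}.
$$
If $Y_B(0)=0$, then $B_1^T=-B_1$, and so
$$
Y_B(\gamma)+Y_B(\gamma)^T=-2\lan\gamma,\xi\ran\sin\lan\gamma,\vt\ran\,(B_0+B_0^T).
$$
If also $Y_B(\gamma)=0$, then $B_0$ is antisymmetric, so $B_0=0$. Now $0=Y_B(\gamma)=2i\sin\lan\gamma,\vt\ran B_1$ gives $B_1=0$. This proves \eqref{det}.

By \eqref{HF} and Lemma \ref{stat}.i, the derivative $\dot X_0$ vanishes on the diagonal. By \eqref{Yt} its source is $Y_B$ with $B=(B(0),\dot B(0))$. Property (I) gives $s_0=0$, which contradicts (II).

\medskip
\noindent\emph{Case 2.} There are finitely many points with $2\vt=0$, so $\vt$ is constant on $O$. By Lemma \ref{stat}.ii, the second derivative $\ddot X_0$ vanishes on the diagonal. Since $e^{i\lan m,\vt\ran}=e^{-i\lan m,\vt\ran}$, its source has the form
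\begin{equation}\label{Y2}
e^{i\lan m,\vt\ran}\big(C_0+\lan m,\xi\ran C_1+\lan m,\xi\ran^2C_2\big).
\end{equation}
Here $C_0$ and $C_2$ are symmetric, $C_1$ is antisymmetric, and $C_2=-B(0)-B(0)^T$.

Let $\cB$ be the vector space of all triples $(C_0,C_1,C_2)$ with these symmetries, and define $Y_B$ by \eqref{Y2}. Choose $\gamma\in\cG$ with $\lan\gamma,\xi\ran\ne0$. Then \eqref{det} follows by separating the symmetric and antisymmetric parts of $Y_B(\gamma)$. Property (I) gives $C_2=0$. Its trace is $-2|s_0|^2$, and this contradicts (II).

\medskip
\noindent\emph{Case 3.} Let $\psi$ and $\tilde\psi$ be the normalized eigenfunctions. By Lemma \ref{stat}.i, both $|\psi(x)|^2$ and $|\tilde\psi(x)|^2$ equal $\partial E/\partial Q(x)$. So the function
$$
X(x,y)=2\Re\big(\overline{\psi(x)}\,\psi(y)\big)-2\Re\big(\overline{\tilde\psi(x)}\,\tilde\psi(y)\big)
$$
vanishes on the diagonal. Its source is
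\begin{equation}\label{Y3}
B_0e^{i\lan m,\vt\ran}+B_0^Te^{-i\lan m,\vt\ran}-B_1e^{i\lan m,\tilde\vt\ran}-B_1^Te^{-i\lan m,\tilde\vt\ran},
\end{equation}
where $B_0=\bar ss^T$ with $s=\Phi\psi|_D$, and $B_1$ is formed from $\tilde\psi$ in the same way.

Let $\cB$ consist of all pairs of matrices of rank at most one, and define $Y_B$ by \eqref{Y3}. By Lemma \ref{gam}.ii, choose $\gamma\in\cG$ with $\cos\lan\gamma,\vt\ran\ne\cos\lan\gamma,\tilde\vt\ran$. If $Y_B(0)=0$, then $B_0+B_0^T$ and $B_1+B_1^T$ are the same matrix $C$, and
$$
Y_B(\gamma)+Y_B(\gamma)^T=2\big(\cos\lan\gamma,\vt\ran-\cos\lan\gamma,\tilde\vt\ran\big)C .
$$
So $Y_B(\gamma)=0$ forces $C=0$, and then $B_0=B_1=0$. Thus \eqref{det} holds, and (I) again contradicts (II).

\medskip
\noindent\emph{Case 4.} We may assume that $\mu$ is constant on $O$, and that $2\vt=0$ either everywhere or nowhere on $O$. Then $P$ is analytic in $Q$. Let $\mathbf 1_x$ be the coordinate projection corresponding to $x\in V_\Lambda$. Differentiate $(H(\vt)-E)P=0$ in $Q(x)$ and multiply by $P$ on the left. We obtain
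\begin{equation}\label{PxP}
P\,\mathbf 1_xP=\frac{\partial E}{\partial Q(x)}\,P-\sum_{j=1}^d\frac{\partial\vt_j}{\partial Q(x)}\,P\,\partial_jH(\vt)P .
\end{equation}
If $2\vt=0$, then $\vt$ is constant, so $P\,\mathbf 1_xP$ is a multiple of $P$. It has rank at most $1<\mu$, hence it vanishes. Summing over $x$ gives $P=0$, which is absurd.

Let $2\vt\ne0$. Some nonzero Hermitian operator on the eigenspace is orthogonal, for the trace pairing, to all the operators \eqref{span}. Let $\psi_1,\dots,\psi_\mu$ be an orthonormal basis of its eigenvectors, with eigenvalues $c_1,\dots,c_\mu$. By \eqref{PxP}, $\sum_kc_k|\psi_k(x)|^2=0$ for all $x$. So the function
$$
X(x,y)=2\Re\sum_{k=1}^\mu c_k\overline{\psi_k(x)}\,\psi_k(y)
$$
vanishes on the diagonal. Its source is
$$
Y_B(m)=Be^{i\lan m,\vt\ran}+B^Te^{-i\lan m,\vt\ran},\qquad B=\sum_kc_k\bar s_ks_k^T,\quad s_k=\Phi\psi_k|_D .
$$
Let $\cB$ be the space of all $\kappa\times\kappa$ matrices, and choose $\gamma\in\cG$ with $\sin\lan\gamma,\vt\ran\ne0$. Then \eqref{det} holds, and (I) gives $B=0$. But the vectors $s_k$ are linearly independent by (II), and not all $c_k$ vanish. Hence $B\ne0$. This contradiction completes the proof. \qed

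\section{Perturbations of the weights}

\subsection{Changing the phases of an eigenfunction.}
Let $S\subset V_\Lambda$ be nonempty, and let $\tilde S\subset V$ be its preimage. We denote by $\cA$ the space of functions $\alpha:\tilde S\to\R$ which take equal values at adjacent vertices and satisfy
$$
\alpha(x+m)=\alpha(x)+\lan m,\xi\ran,\qquad x\in\tilde S,\quad m\in\Lambda,
$$
for some vector $\xi=\xi(\alpha)\in\R^d$.

For each $w\in\partial S$ we fix a representative in $V$, and we let $V(w)$ be the set of its neighbours in $\tilde S$. Different pairs $(w,y)$ with $y\in V(w)$ give different edges of $\Gamma_\Lambda$. So the \emph{boundary weights} $a_{wy}$ are independent parameters.

\begin{lemma}\label{dimA}
Let $S$ be connected. Then $\dim\cA=1+d-r(S)$, and $\xi(\alpha)=0$ only for constant $\alpha$. For $B\subset\partial S$, let $\cA_B$ consist of those $\alpha\in\cA$ which are constant on $V(w)$ for each $w\in B$. Then $\cA_B$ has codimension $r(S,B)-r(S)$ in $\cA$.
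\end{lemma}

\begin{proof}
The components of $\tilde S$ are translates of one of them. The stabilizer of this component is the group of indices of closed paths in $S$. Hence $\alpha$ is determined by one value and by $\xi$, and $\xi$ can be any vector orthogonal to those indices.

The elements of $\cA_B$ are exactly those which extend, in the same manner, to the lift of the connected subgraph defining $r(S,B)$. The same argument gives $\dim\cA_B=1+d-r(S,B)$.
\end{proof}

Suppose that $\psi$ satisfies \eqref{floq}, is supported in $\tilde S$, and solves $(H-E)\psi=0$ at all vertices of $\tilde S$. For $\alpha\in\cA$, the function $\psi e^{i\alpha}$ has the same properties, with quasimomentum $\vt+\xi(\alpha)$. It is an eigenfunction if and only if $b(\alpha)=0$, where
\begin{equation}\label{b}
b:\cA\to\C^{\partial S},\qquad b_w(\alpha)=\sum_{y\in V(w)}a_{wy}\psi(y)e^{i\alpha(y)} .
\end{equation}

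\begin{lemma}\label{AB}
The following holds for generic $(a,Q)$. Let a simple eigenvalue have a local extremum $E$ at $\vt$. Let $\psi$ be the normalized eigenfunction, $S$ its support, and $\cK$ the kernel of the Hessian. Then

i) for every $\xi\in\cK$ we have $\partial_\xi|\psi(x)|^2=0$ for all $x$, and $\xi=\xi(\alpha)$ for some $\alpha\in\ker db(0)$;

ii) the real linear map $db(0):\cA\to\C^{\partial S}$ is onto.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{sel} gives a ball $O$ and an analytic family $(\vt,E,\psi)$ of such extrema, with $S$ and $\dim\cK$ constant, for which i) or ii) fails at every $p\in O$. We show that i) holds everywhere on $O$ and that ii) holds somewhere.

i) Since $\dim\cK$ is constant, every $\xi\in\cK$ extends to an analytic family of kernel vectors. Let $\psi_t$ be the normalized eigenfunction along the curve of Lemma \ref{stat}.iii, analytic in $t$, with $\psi_0=\psi$. By \eqref{HF}, the quantities
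$$
|\psi_t(x)|^2\qquad\text{and}\qquad \Re\big(\overline{\psi_t(x)}\,\psi_t(y)\big),\quad x\sim y,
$$
are constant up to $O(t^3)$. This gives the first assertion, and it gives $\dot\psi_0=0$ outside $\tilde S$.

On $\tilde S$ we can write $\psi_t=\psi e^{i\alpha_t}(1+O(t^3))$, with $\alpha_t$ real and $\alpha_0=0$. Put $\alpha=\dot\alpha_0$. For adjacent $x,y\in\tilde S$, let $\beta$ be the argument of $\overline{\psi(x)}\psi(y)$. Then
$$
\cos\big(\beta+\alpha_t(y)-\alpha_t(x)\big)=\cos\beta+O(t^3).
$$
This forces $\alpha(x)=\alpha(y)$: use the first derivative if $\sin\beta\ne0$, and the second if $\sin\beta=0$. Together with \eqref{floq}, this shows that $\alpha\in\cA$ and $\xi(\alpha)=\xi$. Finally, $\dot\psi_0=i\alpha\psi$ solves $(H-E)\dot\psi_0=0$. At the vertices $w\in\partial S$ this equation reads $db(0)\alpha=0$.

ii) By \eqref{HF} and Lemma \ref{stat}.i, the derivatives of $E$ in the boundary weights vanish on $O$. Hence all the other derivatives of $E$ are independent of the boundary weights. These derivatives are the numbers $|\psi(x)|^2$ and $2\Re(\overline{\psi(x)}\psi(y))$ for $x\sim y$.

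Fix $p_0\in O$, and let $p\in O$ differ from $p_0$ only in the boundary weights. By continuity, the phase differences of $\psi$ along the edges inside $\tilde S$ do not change. So $\psi(p)=\psi(p_0)e^{i\alpha(p)}$, where $\alpha(p)\in\cA$ is analytic and $\alpha(p_0)=0$. Differentiate the equations at the vertices of $\partial S$ in $a_{wy}$, at $p=p_0$. We find that the range of $db(0)$ contains the vector whose $w$-th coordinate is $\psi(y)$ and whose other coordinates vanish.

It remains to find $p_0$ such that, for every $w\in\partial S$, the numbers $\psi(y)$, $y\in V(w)$, span $\C$ over $\R$. By analyticity it is enough to do this for each $w$ separately. Suppose that it fails for some $w$ on all of $O$, and fix $y_0\in V(w)$. Then the ratios $\psi(y)/\psi(y_0)$ are real and nonzero. Their moduli do not depend on the boundary weights, so by continuity neither do the ratios. But then
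$$
\sum_{y\in V(w)}a_{wy}\,\psi(y)/\psi(y_0)=0
$$
cannot hold on an open set of boundary weights.
\end{proof}

\subsection{Proof of Theorem \ref{T2}.}
i) The first assertion is Lemma \ref{simple}. Let $(a,Q)$ be as in Lemma \ref{AB}, and put $E=\lambda_n(\vt_0)$. Every point near $\vt_0$ at which $E$ is an eigenvalue is again a local extremum of $\lambda_n$, and hence a critical point. So the tangent vector at $\vt_0$ of any curve of such points lies in $\cK$.

Suppose that $S$ is disconnected, and let $S_1$ be a component. Multiply $\psi$ by $e^t$ on $\tilde S_1$. This preserves the equation on $\tilde S$. By Lemma \ref{AB}.ii and the implicit function theorem, a further factor $e^{i\alpha_t}$, with $\alpha_t\in\cA$ analytic and $\alpha_0=0$, restores the equation on $\partial S$. We get eigenfunctions with eigenvalue $E$ along the curve $\vt_0+\xi(\alpha_t)$. Its tangent vector lies in $\cK$. By Lemma \ref{AB}.i, the moduli of the normalized eigenfunctions are stationary at $t=0$. But the ratio of their norms on $S_1$ and on $S\sm S_1$ is proportional to $e^t$. This contradiction shows that $S$ is connected.

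Let $B\subset\partial S$. The components of $db(0)$ indexed by $B$ map $\cA$ onto $\C^B$. They vanish on $\cA_B$, because $b(0)=0$. Lemma \ref{dimA} now gives \eqref{trap}, so $S$ is a trap.

Near $0$, the set $b^{-1}(0)$ is an analytic manifold of dimension $1+\delta(S)$ with tangent space $\ker db(0)$. It is invariant under the addition of constants. Its image under $\alpha\mapsto\vt_0+\xi(\alpha)$ is a manifold $\mathcal M$ of dimension $\delta(S)$, on which $\lambda_n=E$. The tangent space of $\mathcal M$ at $\vt_0$ is contained in $\cK$, and it contains $\cK$ by Lemma \ref{AB}.i. Thus $\dim\cK=\delta(S)$.

Finally, the points near $\vt_0$ with $\nabla\lambda_n\in\cK$ form a manifold of dimension $\dim\cK$. It contains the level set $\{\lambda_n=E\}$, which contains $\mathcal M$. So all three sets coincide near $\vt_0$.

\medskip
ii) Choose positive weights on the edges inside $S$ and any potential on $S$. Let $H_S(\vt)$ be the principal submatrix of $H(\vt)$ on $S$. By the Perron--Frobenius theorem, the largest eigenvalue $E$ of $H_S(0)$ is simple and has a positive eigenvector $\psi$. Since $\lan H_S(\vt)f,f\ran\le\lan H_S(0)|f|,|f|\ran$, we have $H_S(\vt)\le E$ for all $\vt$. Extend $\psi$ periodically to $\tilde S$ and by zero elsewhere.

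For $w\in\partial S$ fix $y_0(w)\in V(w)$, and consider the set of functionals $\alpha(y)-\alpha(y_0(w))$, $y\in V(w)$, on $\cA$. By Lemma \ref{dimA} and \eqref{trap}, the union of these sets over $w\in B$ has rank at least $2|B|$. Apply Proposition \ref{mat}.iii with each set listed twice. It gives vertices $y_1(w),y_2(w)\in V(w)$ such that the $2|\partial S|$ functionals
$$
\varphi_{w,j}(\alpha)=\alpha(y_j(w))-\alpha(y_0(w)),\qquad w\in\partial S,\quad j=1,2,
$$
are linearly independent.

Put $a_{wy}=1/\psi(y)$ for $y=y_0(w),y_1(w),y_2(w)$. For the moment let the other boundary weights be zero. Then
$$
b_w(\alpha)=e^{i\alpha(y_0(w))}\big(1+e^{i\varphi_{w,1}(\alpha)}+e^{i\varphi_{w,2}(\alpha)}\big).
$$
At a point where $\varphi_{w,j}=2\pi j/3$ for all $w$ and $j$, the map $b$ vanishes and $db$ is onto. The existence of such a point survives small changes of the parameters, since $\psi$ depends on them continuously. So we may make all boundary weights positive.

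Choose the remaining weights positive. Take $Q$ so large outside $S$ that $H_{V_\Lambda\sm S}(\vt)>E+1$ for all $\vt$. With $k=|S|$, the minimax principle gives
$$
\lambda_k(\vt)\le E<E+1<\lambda_{k+1}(\vt),\qquad\vt\in\T_\Lambda .
$$
Every zero $\alpha$ of $b$ gives $\lambda_k(\xi(\alpha))=E$. Hence $E$ is the edge of a gap and is attained on a manifold of dimension $\delta(S)$. All the conditions that we imposed are open.

\medskip
iii) If all traps have defect zero, then i) shows that the spectral edges are generically regular. Otherwise ii) gives an open set of parameters with an edge that is not regular. For $d\le2$ no trap has positive defect. \qed

\subsection{The diamond lattice and the square lattice.}\label{ex}
The fundamental graph of the $d$-dimensional diamond lattice has two vertices joined by $d+1$ edges. Its band functions are
$$
\frac{Q_1+Q_2}2\pm\sqrt{\frac{(Q_1-Q_2)^2}4+\Big|a_0+\sum_{j=1}^da_je^{i\vt_j}\Big|^2}.
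$$
For $d\ge2$ either vertex is a trap, with $r(S)=0$, $r(S,\partial S)=d$ and $\delta(S)=d-2$. If $Q_1\ne Q_2$ and the weights are close to $1$, then the gap edges are $Q_1$ and $Q_2$. They are attained where the polygon with sides $a_0,a_1e^{i\vt_1},\dots,a_de^{i\vt_d}$ closes. For the hexagonal lattice, $d=2$, this happens at two points. For $d=3$ it happens on curves.

Next let $\Gamma$ be the square lattice with unit weights. Let $\Lambda$ be generated by $(1,-1)$ and $(\nu,0)$, where $\nu\ge2$. The potential takes the value $Q_j$ on the diagonals $x_1+x_2\equiv j \pmod\nu$. A function which alternates in sign along one diagonal and vanishes elsewhere is annihilated by $A$. So $Q_j$ is an eigenvalue of $H(\vt)$ on the whole line $\vt_1-\vt_2=\pi$.

Suppose that $Q_j>Q_k+4$ for all $k\ne j$. Then the minimax principle gives $\lambda_{\nu-1}<Q_j\le\lambda_\nu$ everywhere. Thus $Q_j$ is a spectral edge which is not regular, for an open set of potentials and for arbitrarily large $\nu$. The case $\nu=2$ is the example of \cite{FK18}; see also \cite{PS17}, \cite{FK24}.

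\section{Appendix}

\subsection{Properties of matrices.}
Item ii) below is a form of the rank formula for mixed matrices, see \cite{AC81}, \cite{M00}. It is an algebraic analogue of Menger's theorem, and we include its short proof. Item iii) is Rado's theorem \cite{R42}.

\begin{proposition}\label{mat}
i) A matrix of rank $\kappa$ with at most $\varkappa$ nonzero entries in each row and each column has at most $\kappa\varkappa^2$ nonzero entries.

ii) Let $A$ be a square matrix indexed by the disjoint union of finite sets $D$ and $R$, and let $F\subset R$. For a generic diagonal matrix $W$ on $R$, the rows of $(A_R+W)^{-1}A[R,D]$ indexed by $F$ form a matrix of rank
$$
\min\big\{\rank A[(D\cup R)\sm D',D']:\ D\subset D'\subset(D\cup R)\sm F\big\}.
$$

iii) Let $X_1,\dots,X_k$ be finite subsets of a vector space. Suppose that the union of any $l$ of them spans a space of dimension at least $l$, for every $l$. Then there are linearly independent vectors $v_j\in X_j$, $1\le j\le k$.
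\end{proposition}

\begin{proof}
i) Some $\kappa$ columns span the column space. They have nonzero entries in at most $\kappa\varkappa$ rows, and all the other rows of the matrix vanish.

ii) Put $Z=R\sm F$ and $M=(A+W)[R,D\cup Z]$. The kernel of the matrix in question is isomorphic to the space of functions $f$ on $D\cup R$ with $f|_F=0$ and $(A+W)f=0$ on $R$. This space is $\ker M$. So the rank in question equals $\rank M-|Z|$.

Let $M_0$ be a matrix over a field, with a row and a column labelled $z$, and let $w$ be an indeterminate. We claim that
\begin{equation}\label{one}
\rank(M_0+we_ze_z^T)=\min\Big\{\rank\begin{pmatrix}M_0&e_z\end{pmatrix},\ \rank\begin{pmatrix}M_0\\ e_z^T\end{pmatrix}\Big\}.
\end{equation}
The inequality $\le$ is clear. If the minimum equals $\rank M_0$, the opposite inequality follows by setting $w=0$. Otherwise $e_z$ lies neither in the column space nor in the row space of $M_0$. Then the kernel of $M_0+we_ze_z^T$ is the proper subspace $\{f\in\ker M_0:\ f(z)=0\}$ of $\ker M_0$, so the rank increases by one. This proves \eqref{one}.

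The right side of \eqref{one} is one more than the smaller of the two ranks obtained from $M_0$ by deleting the row $z$ or the column $z$. Apply this to $M$ for each $z\in Z$ in turn, over the field of rational functions of the remaining entries of $W$. We obtain
$$
\rank M=|Z|+\min_{Z_1\subset Z}\rank A[R\sm Z_1,\,D\cup Z_1],
$$
which is the assertion.
\end{proof}

\subsection{Properties of lattices and periodic graphs.}

\begin{lemma}\label{gam}
i) If $2\vt\ne0$ in $\T_\Lambda$ and $\xi\ne0$, then $\lan\gamma,\xi\ran\sin\lan\gamma,\vt\ran\ne0$ for some $\gamma\in\cG$.

ii) If $\tilde\vt\ne\pm\vt$ in $\T_\Lambda$, then $\cos\lan\gamma,\vt\ran\ne\cos\lan\gamma,\tilde\vt\ran$ for some $\gamma\in\cG$.
\end{lemma}

\begin{proof}
i) Choose $j$ and $k$ with $\lan\gamma_j,\xi\ran\ne0$ and $\sin\lan\gamma_k,\vt\ran\ne0$. If neither $\gamma_j$ nor $\gamma_k$ works, then $j\ne k$, $\sin\lan\gamma_j,\vt\ran=0$ and $\lan\gamma_k,\xi\ran=0$. In this case $\gamma_j+\gamma_k$ works.

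ii) Suppose that all these cosines agree. Put $s_j=\sin\lan\gamma_j,\vt\ran$ and $\tilde s_j=\sin\lan\gamma_j,\tilde\vt\ran$. Then $s_js_k=\tilde s_j\tilde s_k$ for all $j$ and $k$. Hence $\tilde s=\pm s$, and so $\tilde\vt=\pm\vt$.
\end{proof}

\begin{proposition}\label{coarse}
There is $\varepsilon=\varepsilon(\Gamma)>0$ with the following property. For every period lattice $\Lambda$ and every $\gamma\in\cG$, the graph $\Gamma$ can be drawn in $\R^d$, with straight edges of length less than $1$ and possibly with crossings, so that $\Lambda$ acts by the translations
$$
q_1\Z\times\dots\times q_d\Z,\qquad q_j\ge\varepsilon\ell(\Lambda),\qquad \gamma=q_1e_1 .
$$
Moreover, each $z\in\R^d$ can be assigned a nonempty finite connected set $[z]\subset V$, with $[z+m]=[z]+m$ for $m\in\Lambda$, so that the sets $[Z]=\bigcup_{z\in Z}[z]$ have these properties:

i) every vertex of $[Z]$ is at distance less than $1$ from $Z$;

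ii) $[Z]$ contains all vertices located in $Z$, and both ends of every edge meeting $Z$;

iii) if $Z$ is connected, then so is $[Z]$.
\end{proposition}

\begin{proof}
First place the vertices in $\R^d$ so that $\Z^d$ acts by the standard translations. Choose $r$ larger than all edge lengths and such that every ball of radius $r$ contains a vertex. Since $\Gamma$ is connected, some finite connected set $K$ contains all vertices within distance $2r$ of the cube $[0,1]^d$. Put $[z]=K+\lfloor z\rfloor$, where the integer part is taken in each coordinate.

Then ii) holds. If $|z-z'|\le r$, then $[z]$ and $[z']$ have a common vertex, and this gives iii). There is also $r_1=r_1(\Gamma)>r$ such that $[z]$ lies within distance $r_1$ of $z$.

The vector $\gamma$ belongs to a basis $\gamma_1'=\gamma,\gamma_2',\dots,\gamma_d'$ of $\Lambda$ with $\prod_j|\gamma_j'|\le2h_d\det\Lambda$. Indeed, if $\gamma=\gamma_j+\gamma_k$, we substitute it for the longer of $\gamma_j,\gamma_k$ in \eqref{LLL}. The matrix with the unit columns $\gamma_j'/|\gamma_j'|$ has determinant at least $1/(2h_d)$ in modulus. So the norm of its inverse is at most a constant $C_d$ depending only on $d$.

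Put $\varepsilon=1/(2C_dr_1)$, and apply to the drawing the linear map which sends $\gamma_j'/|\gamma_j'|$ to $\varepsilon e_j$. This map has norm at most $1/(2r_1)$. It yields the required drawing, with $q_j=\varepsilon|\gamma_j'|$.
\end{proof}

\end{document}
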